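\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\pp}{\mathfrak p}
\newcommand{\mm}{\mathfrak m}
\newcommand{\A}{\mathcal A}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\BB}{\mathcal B}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\bu}{\mathbf u}
\newcommand{\bm}{\mathbf m}
\newcommand{\vac}{|0\rangle}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{\large\bf Kazhdan--Lusztig character formula for the deformed
$W$-algebra ${\cal W}_{q,t}(\g)$ of type $ADE$}
\author{Claude}
\date{Autonomous unpublished manuscript}

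\begin{document}
\maketitle

\begin{abstract}
We determine the characters of all irreducible highest weight modules of the
deformed $W$-algebra ${\cal W}_{q,t}(\g)$, where $\g$ is simply laced and none of
the parameters $q_1,q_2,q_1q_2$ is a root of unity. They are given by
Kazhdan--Lusztig polynomials of a finite or affine Weyl group attached to the
highest weight. In particular, the deformed minimal models of types $A$, $D$, $E$
have the same characters as the conformal ones. The proof uses a Whittaker
functional to glue the dual Verma modules into a sheaf on a moment graph, and
shows that this sheaf is a sum of Braden--MacPherson sheaves.
\end{abstract}

\section{Introduction}

The deformed $W$-algebra ${\cal W}_{q,t}(\g)$ was introduced for
$\g=\mathfrak{sl}(2)$ in \cite{SKAO}, for $\mathfrak{sl}(N)$ in \cite{AKOS,FF},
and for every simple Lie algebra in \cite{FR}. Much is now known about its
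currents \cite{Nek,KP,Ass} and, in type $A$ and for the superalgebras $A(M,N)$,
about their quadratic relations \cite{Odake,Kojima}. Less is known about its
representations. For the conformal $W$-algebra, the irreducible characters were
found by Arakawa \cite{Ara}, following the conjecture of Frenkel, Kac and
Wakimoto \cite{FKW}. Our aim is to solve the same problem for the deformed
algebra.

The problem goes back to the first applications. The free field approach to
restricted solid-on-solid models assumes that the deformed minimal modules have
the same size as the conformal ones \cite{LP}. Felder-type complexes were
constructed for this purpose in type $A$ \cite{JLMP,FJMOP}, and modules with the
minimal characters of type $A$ were obtained from the quantum toroidal algebra
\cite{FFJMM}. The Kac determinant of the deformed Virasoro algebra was computed
in \cite{SKAO,BP}. We know of no earlier character formula for arbitrary highest
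weights in general rank, and of none for the minimal models of types $D$ and $E$.

Let us recall the situation in rank one. The deformed Virasoro current satisfies
$$
f\Bigl(\frac wz\Bigr)\mathsf T(z)\mathsf T(w)-f\Bigl(\frac zw\Bigr)\mathsf T(w)\mathsf T(z)
=\frac{(1-q_1)(1-q_2)}{1-q_1q_2}
\left(\delta\Bigl(\frac{w}{q_1q_2z}\Bigr)-\delta\Bigl(\frac{q_1q_2w}{z}\Bigr)\right).
$$
The Verma module of highest weight $u+u^{-1}$ has a singular vector of level $rs$
when $u^2=q_1^rq_2^s$ with $r,s\ge1$. In higher rank the highest weight is given
by a point $a$ of the maximal torus, and we consider all solutions
$(\alpha,r,s)$ of
$$
e^\alpha(a)=q_1^rq_2^s\qquad(\alpha\ \text{a root},\ r,s\in\Z).
$$
They are the real roots of a Lie algebra $\kk$, which is a sum of
finite-dimensional or affine algebras. The coordinate $s$ defines a weight $\mu$
of $\kk$, and the coordinate $r$ defines a grading. Our main result,
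Theorem \ref{thm:main}, is
$$
\ch L_\kk(\mu-\rho)=\sum_y c_y\ch M_\kk(y-\rho)
\quad\Longrightarrow\quad
\ch L(a)=\frac{\sum_y c_y\,\zeta^{\,r(\mu-y)}}{\prod_{k\ge1}(1-\zeta^k)^{\rk\g}}.
$$
It holds for every $a$, including at the resonances $q_1^{r_0}q_2^{s_0}=1$. It
also covers modules that have no conformal counterpart.

We do not pass through a conformal limit or a Drinfeld--Sokolov functor. We show
directly that the dual Verma modules are the stalks of a sum of
Braden--MacPherson sheaves \cite{BM}, and then apply Fiebig's description of
these sheaves \cite{Fie}. The essential step is to normalize all embeddings of
Verma modules coherently, which we do with a Whittaker functional.

Several of the ideas have earlier sources. The Whittaker functor replaces
Soergel's functor in Backelin's work \cite{Bac}. Theorem \ref{thm:whit} is
modelled on the fact that a Virasoro singular vector of level $d$ contains the
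monomial $L_{-1}^d$; see \cite{Ast}. Whittaker vectors of deformed $W$-algebras
of type $A$ appear in \cite{AY,Taki,Neg}. Reduction to rank one along root
hyperplanes is used for conformal $W$-algebras in \cite{BFN}. Our distinguished
Dynkin node is the one chosen in \cite{DZ}.

Section \ref{s2} fixes the notation and recalls the $W$-currents.
Section \ref{s3} constructs the Verma modules and the Whittaker functional.
Section \ref{s4} states and proves the character formula, and Section \ref{s5}
discusses what remains open. The Appendix proves the reduction to rank one.

\section{Preliminaries}\label{s2}

This section collects the definitions and the known facts in rank one.

\subsection{Notation}

Let $\g$ be a simple Lie algebra of type $A$, $D$ or $E$ and of rank $l$. We write
$\Delta$, $Q$, $P$, $W$ for its roots, root lattice, weight lattice and Weyl
group, and $\alpha_i,\omega_i$ for the simple roots and fundamental weights.
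Roots have square length $2$. We write $i\sim j$ for adjacent nodes, and set
$$
\sum_d p_l(d)\zeta^d=\prod_{k\ge1}(1-\zeta^k)^{-l},\qquad
\delta(z)=\sum_{n\in\Z}z^n.
$$

Until Section \ref{s4}, $q_1$ and $\tau$ are indeterminates and $q_2=\tau^2/q_1$.
The parameters of \cite{FR} are $q=q_1^{1/2}$, $t=q_2^{-1/2}$. Those of
\cite{Kojima} are given by $x=\tau$, $x^{2r}=q_1$. Set
$$
\A_0=\C[q_1^{\pm1},\tau^{\pm1}]\Bigl[\frac1{1-\tau^n}\Bigr]_{n\ge1},\qquad
\A=\A_0\Bigl[\frac1{1-q_1^n},\frac1{1-q_2^n}\Bigr]_{n\ge1},\qquad
\OO=\A[P].
$$
The ring $\OO$ has the $\A$-basis $e^\kappa$ $(\kappa\in P)$, and we put
$X_i=e^{-\alpha_i}$. A \emph{point} $a$ with values in an $\A$-algebra $B$ is an
$\A$-algebra homomorphism $\OO\to B$. For $\beta\in Q$ and $c\in B^\times$, the
point $ac^\beta$ is defined by $e^\kappa(ac^\beta)=e^\kappa(a)c^{(\kappa,\beta)}$.

Let $o$ be the trivalent node in types $D,E$, and an end node in type $A$. The
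components of the diagram with $o$ removed are chains, which we call \emph{arms}.
When we consider one arm, we number its nodes $1,\dots,N-1$ towards $o$ and give
$o$ the number $N$. Put $\xi(\kappa)=(\omega_o,\kappa)/(\omega_o,\omega_o)$.
Since $\xi(\alpha_i)=0$ for $i\ne o$, we have
\begin{equation}\label{xi}
\xi(\omega_o)=1,\qquad \xi(\omega_k)=k/N\quad(1\le k\le N-1).
\end{equation}
Moreover $\xi$ is positive on $\alpha_o$ and on every nonzero dominant weight.

\subsection{$W$-currents}

Let $C_{ii}(\tau)=\tau+\tau^{-1}$, let $C_{ij}(\tau)=-1$ for $i\sim j$, and let
the other entries vanish. The zeros of $\det C(\tau)$ are roots of unity, so
$C(\tau^n)$ is invertible over $\A_0$. The Heisenberg algebra has generators
$\mathsf y_i[n]$ $(n\ne0)$ with
$$
\mathsf a_j[n]=\sum_iC_{ij}(\tau^n)\mathsf y_i[n],\qquad
[\mathsf a_i[n],\mathsf y_j[m]]
=-\frac{(1-q_1^n)(1-q_2^n)}{n\,\tau^{n}}\,\delta_{ij}\delta_{n+m,0}.
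$$
Let $F=\bigoplus_{d\ge0}F_d=\OO[\mathsf y_i[-n]]_{n\ge1}\vac$ be the Fock space,
graded by level, and let $F(a)$ be its specialization at a point $a$. Set
$$
Y_i(z)=e^{\omega_i}:\exp\Bigl(\sum_{n\ne0}\mathsf y_i[n]z^{-n}\Bigr):,\qquad
A_j(z)=e^{\alpha_j}:\exp\Bigl(\sum_{n\ne0}\mathsf a_j[n]z^{-n}\Bigr):.
$$

The $W$-currents are the fundamental $qq$-characters \cite{Nek,KP}. Fix a node
$i$. Let $\mathfrak M_v$ be the Nakajima quiver variety \cite{Nak} with dimension
vector $v$ and one-dimensional framing at $i$, and let $V_j$ be its tautological
bundles. Only finitely many $\mathfrak M_v$ are nonempty. We let $\C^\times$ act
with weight $\tau^{-1}$ on every arrow. Then
\begin{equation}\label{T}
T_i(z)=\sum_{n\in\Z}T_i[n]z^{-n}
=\sum_v q_1^{\frac12\dim\mathfrak M_v}\,
\chi\Bigl(\mathfrak M_v,\ \Lambda_{-1/q_1}(T^*\mathfrak M_v)\otimes
:Y_i(z)\prod_jA_j(zV_j)^{-1}:\Bigr).
\end{equation}
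Here $\Lambda_y=\sum_k y^k\Lambda^k$, and $A_j(zV_j)$ is the product of the
$A_j(zb)$ over the $K$-theoretic Chern roots $b$ of $V_j$. The equivariant Euler
characteristic $\chi$ is computed by localization to the fixed locus, which is
projective. Its denominators are therefore invertible in $\A_0$, and
\begin{equation}\label{lead}
e^{-\omega_i}T_i(z)\ \text{is defined over}\ \A_0[X_1,\dots,X_l]\
\text{and equals}\ e^{-\omega_i}Y_i(z)\ \text{at}\ X=0.
\end{equation}
In type $A$ each nonempty $\mathfrak M_v$ is a point, and (\ref{T}) gives the
currents of \cite{AKOS,FF}. By ${\cal W}_{q,t}(\g)$ we mean the algebra generated
by the modes $T_i[n]$. We write $T_i[0]\vac=\chi_i\vac$ with $\chi_i\in\OO$.

\subsection{Deformed Virasoro subalgebras}

Let $K$ be a field containing $\A$, and fix a node $j$. The Fock space over $K$
is a tensor product $F^{j}\otimes F^{\perp}$. The first factor is generated by the
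$\mathsf a_j[-n]$, and the second by the $\mathsf y_k[-n]$ with $k\ne j$. For
$u\in K^\times$ the deformed Virasoro algebra acts on $F^j$ by
$$
\mathsf T(z;u)=\mathsf Y(z)+:\mathsf Y(z\tau^{-2})^{-1}:,\qquad
\mathsf Y(z)=u:\exp\Bigl(\sum_{n\ne0}\frac{\mathsf a_j[n]z^{-n}}{\tau^n+\tau^{-n}}\Bigr):.
$$
The structure function is
$f(z)=\exp\sum_{n\ge1}\frac{(1-q_1^n)(1-q_2^n)}{n(1+\tau^{2n})}z^n$. We call this
module $F^j(u)$, and use two known results about it.

\begin{itemize}
\item[(V1)] \cite[Theorem 3.3]{BP} The Verma module of highest weight $u+u^{-1}$
has a basis of ordered monomials in the negative modes. It is irreducible, and
hence isomorphic to $F^j(u)$, unless $u^{\pm2}=q_1^rq_2^s$ for some $r,s\ge1$.
\item[(V2)] \cite[Section 5]{SKAO} If $u^2=q_1^rq_2^s$ with $r,s\ge1$, there is a
nonzero homomorphism $F^j(uq_2^{-s})\to F^j(u)$ raising the level by $rs$.
\end{itemize}

Let $\Pi(u)$ be the matrix whose columns are the ordered monomials in the
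negative modes of $\mathsf T(z;u)$ applied to $\vac$. Let $\Pi'(u)$ be the matrix
whose rows are $\langle0|$ times the opposite monomials in the positive modes. At
level $d$, up to nonzero constants,
\begin{equation}\label{rankone}
\det\Pi(u)=\det\Pi'(u^{-1})
=\prod_{r,s\ge1}\bigl(u-q_1^{-r}q_2^{-s}u^{-1}\bigr)^{p_1(d-rs)}.
\end{equation}
Indeed, the anti-automorphism $\mathsf a_j[n]\mapsto-\tau^{-2n}\mathsf a_j[-n]$
sends $\mathsf T(z;u)$ to $\mathsf T(z^{-1};u^{-1})$, which gives the first
equality. The map in (V2) is injective by (V1), and $\Pi'(u)$ annihilates its
image. So the product divides $\det\Pi(u)$. Finally, the degree of $\det\Pi(u)$
in $u^{\pm1}$ is at most the total number of parts of all partitions of $d$,
which is $\sum_{r,s}p_1(d-rs)$.

\begin{prop}\label{prop:red}
Let $a$ be a $K$-valued point, let $u^2=e^{\alpha_j}(a)$ and let $c\in K^\times$.
If $\phi:F^j(uc)\to F^j(u)$ is a homogeneous homomorphism, then
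$\phi\otimes1:F(ac^{\alpha_j})\to F(a)$ commutes with every $T_i(z)$.
\end{prop}

The proof is in Appendix \ref{app}. When $\phi$ is a screening operator, this is
the defining property of the currents in \cite{FR,KP}.

\section{Verma modules}\label{s3}

In this section we construct the Verma modules over $\OO$ and study a Whittaker
functional on them.

\subsection{Verma modules and the Whittaker functional}

A \emph{word} is a product $\bu=T_{i_1}[n_1]\cdots T_{i_k}[n_k]$. Its level,
weight and degree are
$$
|\bu|=-\sum_bn_b,\qquad \wt\bu=\sum_b\omega_{i_b},\qquad
\deg\bu=\sum_b\bigl(n_b+\xi(\omega_{i_b})\bigr).
$$
A \emph{PBW word} is a word $T_{i_1}[-n_1]\cdots T_{i_k}[-n_k]$ with
$n_1\ge\dots\ge n_k\ge1$. Ties are broken by a fixed order of the nodes in which
$o$ is last. Its opposite is $T_{i_k}[n_k]\cdots T_{i_1}[n_1]$. Let
$M_d\subset F_d$ be the $\OO$-span of the vectors $\bm\vac$, where $\bm$ runs
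over the $p_l(d)$ PBW words of level $d$. Define $M_d'\subset F_d^*$ in the same
way, using $\langle0|$ and the opposite words.

\begin{prop}\label{prop:pbw}
{\rm(i)} Up to a unit, the determinant of the PBW vectors in $F_d$ is
\begin{equation}\label{detP}
D_d=\prod_{\alpha>0}\prod_{r,s\ge1}
\bigl(e^{\alpha/2}-q_1^{-r}q_2^{-s}e^{-\alpha/2}\bigr)^{p_l(d-rs)}.
\end{equation}
{\rm(ii)} For every word $\bu$ we have $\bu\vac=\sum_{\bm}c_{\bu,\bm}\,\bm\vac$,
where $c_{\bu,\bm}$ is $W$-invariant and belongs to
$e^{\wt\bu-\wt\bm}\A_0[X_1,\dots,X_l]$.

\noindent{\rm(iii)} The space $\bigoplus_dM'_d$ is stable under the right action
of the modes. Up to a unit, the determinant of the pairing $M_d'\times M_d\to\OO$ is
\begin{equation}\label{kac}
\prod_{\alpha\in\Delta}\prod_{r,s\ge1}\bigl(1-q_1^rq_2^se^{-\alpha}\bigr)^{p_l(d-rs)}.
\end{equation}
\end{prop}

For a point $a:\OO\to B$, the \emph{Verma module} is
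$M(a)=\bigoplus_dM_d\otimes_\OO B$. By (ii), $M(wa)=M(a)$ for $w\in W$. Each
$\chi_i$ is $W$-invariant with leading term $e^{\omega_i}$, so
$\OO^W=\A[\chi_1,\dots,\chi_l]$. Thus $M(a)$ depends only on the highest weight
$(\chi_i(a))_i$, and over $\C$ every highest weight occurs.

If $B$ is a field, $M(a)$ has a unique irreducible graded quotient $L(a)$. It is
also the irreducible subquotient of $F(a)$ containing $\vac$. By (iii),
$\dim L(a)_d$ is the rank of the pairing $M'_d\times M_d$ at $a$.

The \emph{Whittaker functional} $\psi$ on $M(a)$ takes the value $1$ on the
vectors $T_o[-1]^d\vac$ $(d\ge0)$ and the value $0$ on all other PBW vectors. By
(ii), we can write
\begin{equation}\label{g}
\psi(\bu\vac)=e^{\wt\bu-|\bu|\omega_o}\,g_\bu(X)\in\OO^W,\qquad g_\bu\in\A_0[X].
\end{equation}
Every weight $\kappa$ occurring here satisfies $\xi(\kappa)\le\deg\bu$. Looking
at the dominant weights, we obtain
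\begin{equation}\label{deg}
\psi(\bu\vac)=0\quad(\deg\bu<0),\qquad \psi(\bu\vac)\in\A_0\quad(\deg\bu=0).
\end{equation}
By (\ref{xi}), $T_o[-1]$ has degree $0$ and every other negative mode has
negative degree. Therefore
\begin{equation}\label{whit}
\psi\circ T_i[-n]=\delta_{i,o}\delta_{n,1}\psi\qquad(n\ge1).
\end{equation}
A solution of (\ref{whit}) is determined by its value on $\vac$.

\begin{thm}\label{thm:whit}
Let $\pp$ be a prime ideal of $\OO$ of height at most two, with residue field
$k(\pp)$. For every nonzero $m\in M_d\otimes k(\pp)$ there is a word $\bu$ with
$\psi(\bu m)\ne0$.
\end{thm}

The same statement at all complex points will follow in Corollary \ref{cor:verma}.

\subsection{Proof of Proposition \ref{prop:pbw}}

Put $H_i(z)=\exp(\sum_{n\ge1}\mathsf y_i[-n]z^n)=\sum_nh_{i,n}z^n$. The monomials
in the $h_{i,n}$ $(n\ge1)$ form a basis of $F$. Omitting the factors
$e^{\omega_i}$, we have
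$$
Y_{i_1}(z_1)\cdots Y_{i_k}(z_k)\vac
=\prod_{b<c}\bigl(1+O(z_c/z_b)\bigr)\prod_bH_{i_b}(z_b)\vac .
$$
So for $n_1\ge\dots\ge n_k\ge1$, however the ties are ordered,
\begin{equation}\label{tri}
Y_{i_1}[-n_1]\cdots Y_{i_k}[-n_k]\vac=h_{i_1,n_1}\cdots h_{i_k,n_k}\vac+\cdots,
\end{equation}
where the partitions of the omitted terms strictly dominate $(n_1,\dots,n_k)$.
Let $\mathsf P$ be the matrix of the PBW vectors of level $d$ in this basis. By
(\ref{lead}), $\mathsf P=\widetilde{\mathsf P}(X)\operatorname{diag}(e^{\wt\bm})$,
where $\widetilde{\mathsf P}(0)$ is unitriangular. Counting parts gives
$\sum_\bm\wt\bm=\sum_{r,s}p_l(d-rs)\sum_i\omega_i$. Hence $\det\mathsf P/D_d$ is a
power series in $X$ with constant term $1$.

We now work over the fraction field of $\A$ and adjoin $u=e^{\alpha_j/2}$. Let
$\Pi_j(u)=\Pi(u)\otimes1$ on $F_d$. By (\ref{rankone}), its determinant is a
constant multiple of the factor $D_{d,j}$ of $D_d$ belonging to $\alpha=\alpha_j$.
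By (V1) and Proposition \ref{prop:red}, the map $\Pi_j(u^{-1})\Pi_j(u)^{-1}$ is a
homomorphism $F(a)\to F(s_ja)$ fixing $\vac$, where $a$ is the generic point.
So every vector $m(a)=\bu\vac$ satisfies
\begin{equation}\label{sym}
\Pi_j(u)^{-1}m(a)=\Pi_j(u^{-1})^{-1}m(s_ja).
\end{equation}
The possible poles of the two sides are disjoint, so neither side has a pole.

It follows that $\det\mathsf P/D_{d,j}$ is regular and $s_j$-invariant. Hence
$\det\mathsf P/D_d$ is $W$-invariant and has no pole along any divisor
$e^{\alpha_j}=\text{const}$. Every root is conjugate to a simple root, so it has
no poles at all. A $W$-invariant polynomial in $X$ is constant, and this
proves (i).

Next, the coefficient vector
$\mathsf P^{-1}m=(\Pi_j^{-1}\mathsf P)^{-1}\Pi_j^{-1}m$ is $s_j$-invariant by
(\ref{sym}). By (i), its poles lie on divisors $e^\alpha=\text{const}$ with
$\alpha\ne\pm\alpha_j$. This holds for all $j$, so it is $W$-invariant and
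regular. Its $\bm$-th entry also lies in $e^{\wt\bu-\wt\bm}\A_0[[X]]$, because
$\widetilde{\mathsf P}$ is invertible over $\A_0[[X]]$. This proves (ii).

The Heisenberg commutators form invertible matrices over $\A$. Hence the
monomials in the positive Heisenberg modes give a basis of $F_d^*$, and the same
argument applies to covectors, with $\Pi'$ in place of $\Pi$. It shows that
$\bigoplus M_d'$ is stable. It also shows that the determinant of $M'_d$ in
$F_d^*$ is, up to a unit, (\ref{detP}) with $q_1,q_2$ inverted. The product of
the two determinants gives (\ref{kac}).~~$\Box$

\subsection{Proof of Theorem \ref{thm:whit}}

We need two lemmas. The first treats generic $q_1,q_2$ and arbitrary $a$. The
second treats arbitrary $q_1,q_2$ and a point $a$ at infinity.

\begin{lem}\label{lem:gen}
Fix $d$ and $e\ge0$. Let $\bu$ run over the words of degree $e$ in the modes
$T_i[n]$ with $n\ge0$. Let $\bm$ run over the PBW words of level $d$ and degree
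$-e$. Then the matrix $(\psi(\bu\bm\vac))_{\bu,\bm}$ has entries in $\A_0$, and
its columns are linearly independent.
\end{lem}

\noindent{\it Proof of Lemma \ref{lem:gen}.}
The first assertion is (\ref{deg}). By (\ref{deg}) again, the entries do not
change if each $T_i[0]$ in $\bu$ is replaced by $T_i[0]-\chi_i$.

Put $\hbar=1-q_2$. We localize $\A_0[P]$ at the prime $(\hbar)$ and reduce modulo
$\hbar$. Each positive Heisenberg mode is $\hbar$ times a derivation of the
polynomial ring $F$. So $T_i(z)$ reduces to multiplication by a series
$t_i(z)=\sum_{n\ge0}t_{i,n}z^n$, and
$$
\partial_{i,n}=\hbar^{-1}\bigl(T_i[n]-\delta_{n,0}\chi_i\bigr)\bmod\hbar\qquad(n\ge0)
$$
is a derivation. By (\ref{detP}), the $t_{i,n}$ with $n\ge1$ are polynomial
generators. The functional $\psi$ reduces to the ring homomorphism
$t_{i,n}\mapsto\delta_{i,o}\delta_{n,1}$. We give $\partial_{i,n}$ and $t_{j,m}$
the degrees of $T_i[n]$ and $T_j[-m]$.

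Define $o^*=o$, and $k^*=N-k$ on each arm. We claim that if
$\deg\partial_{i,n}+\deg t_{j,m}=0$, then
\begin{equation}\label{one}
\psi(\partial_{i,n}t_{j,m})\ne0\iff i=j^*.
\end{equation}
By (\ref{g}) and (\ref{deg}), $\psi(T_i[n]T_j[-m]\vac)$ is the coefficient of
$e^{-\beta}$ in $g_{T_i[n]T_j[-m]}$, where
$\beta=\omega_i+\omega_j-(m-n)\omega_o$. Since $\xi(\beta)=0$, it vanishes unless
$\beta$ is a sum of simple roots of the arms. In that case the restriction of
$\omega_i+\omega_j$ to each arm lies in the root lattice of that arm. This forces
$i=j^*$.

Suppose $i=j=o$. Then $m=n+2$ and $\beta=0$, so we may set $X=0$. By (\ref{shift})
below, $\psi(\partial_{o,n}t_{o,m})$ is the reduction of
$\hbar^{-1}[\mathsf y_o[n+1],\mathsf y_o[-n-1]]$. This equals
$(\tau^{n+1}-\tau^{-n-1})\,(C(\tau^{n+1})^{-1})_{oo}$, which is not zero.

Suppose $i$ and $j$ lie on one arm and $i+j=N$, so that $m=n+1$. We may set
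$X_k=0$ outside this arm. Then $T_N=Y_o$, and $T_1,\dots,T_N$ become the currents
of type $\mathfrak{gl}(N)$. More precisely, $T_k(z)$ becomes the $k$-th current of
${\cal W}_{q,t}(\mathfrak{sl}(N))$ times $:\prod_{b=1}^kB(\tau^{k+1-2b}z):$. Here
$B(z)$ is built from the $\mathsf y_o[n]$, which commute with the
$\mathfrak{sl}(N)$ currents. The classical limit of the quadratic relations
(\cite{FR96}; compare \cite[Proposition 4.9]{Kojima}) gives, for $i\le j$,
\begin{align*}
\hbar^{-1}[T_i(z),T_j(w)]\vac\equiv\varphi_{ij}\Bigl(\frac wz\Bigr)t_i(z)t_j(w)
+c\sum_{k=1}^i\Bigl(&\delta\Bigl(\frac{\tau^{i-j-2k}w}{z}\Bigr)t_{i-k}(\tau^kz)t_{j+k}(\tau^{-k}w)\\
&-\delta\Bigl(\frac{\tau^{j-i+2k}w}{z}\Bigr)t_{i-k}(\tau^{-k}z)t_{j+k}(\tau^{k}w)\Bigr).
\end{align*}
Here $t_0=1$ and $c\ne0$. The factors $B$ affect only the scalar series
$\varphi_{ij}$. The generator $t_{o,1}=t_{N,1}$ occurs only in the term $k=i$, so
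$$
\psi(\partial_{i,n}t_{j,n+1})=c\,(\tau^{-Nn-i}-\tau^{Nn+i})\ne0 .
$$
Antisymmetry gives the same formula for $i>j$. This proves (\ref{one}). By
(\ref{xi}), each $t_{j,m}\ne t_{o,1}$ with $m\ge1$ has exactly one partner
$\partial_{j^*,n}$ of opposite degree.

Now divide the row $\bu$ by $\hbar$ to the power of its length, and reduce modulo
$\hbar$. The entries become $\psi(\partial\cdots\partial(t\cdots t))$, which we
expand by the Leibniz rule. By (\ref{deg}), a term can be nonzero only if each
factor $t_{j,m}$ receives derivations of total degree exactly $-\deg t_{j,m}$. So
$t_{o,1}$ receives none, and every other factor receives at least one.

Suppose the reduced columns satisfy a nontrivial linear relation. Among the
columns occurring in it, choose one with the least number of factors different
from $t_{o,1}$. Take the row formed by the partners of these factors. By
(\ref{one}), this row is nonzero on the chosen column and zero on every other
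column of the relation. This is a contradiction.~~$\Box$

\begin{lem}\label{lem:inf}
Let $k$ be a field which is an $\A$-algebra. Give $X_o$ any value in $k$ and set
$X_i=0$ for $i\ne o$. Let $\bu$ run over all words and $\bm$ over the PBW words of
level $d$. Then the columns of $(g_{\bu\bm}(X))_{\bu,\bm}$ are linearly
independent over $k$.
\end{lem}

\noindent{\it Proof of Lemma \ref{lem:inf}.}
We first compute $g_\bu(0)$, omitting the factors $e^{\omega_i}$. Consider the
ring homomorphism on $F$ given by $H_i(z)\mapsto1+\delta_{i,o}z$. It satisfies
(\ref{whit}) with $Y_i$ in place of $T_i$, so it is the value of $\psi$ at $X=0$.
Hence, at $X=0$,
\begin{equation}\label{shift}
\psi\bigl(Y_{i_1}(z_1)\cdots Y_{i_k}(z_k)\vac\bigr)
=\prod_b(1+\delta_{i_b,o}z_b)\ \langle0|Y_{i_1}(z_1)\cdots Y_{i_k}(z_k)\vac .
\end{equation}

Define a second degree by $\deg'T_i[n]=n+\delta_{i,o}$, so that
$\deg'\bu=(\wt\bu-|\bu|\omega_o,\alpha_o)$. The expression (\ref{g}) is
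$s_o$-invariant. So a pure power $X_o^b$ can occur in $g_\bu$ only if
$b\le\deg'\bu$. At our point, therefore, $g_\bu=0$ if $\deg'\bu<0$, and
$g_\bu=g_\bu(0)$ if $\deg'\bu=0$. In the latter case (\ref{shift}) gives
$g_\bu(0)=\langle0|\bu^\sharp\vac$, where $\sharp$ replaces $T_i[n]$ by
$Y_i[n+\delta_{i,o}]$.

Take a nonzero combination $\sum c_\bm\bm$, and let $e$ be the least value of
$-\deg'\bm$ with $c_\bm\ne0$. Since $o$ comes last among equal modes,
$\bm^\sharp$ is still ordered as in (\ref{tri}), apart from final factors
$Y_o[0]$ which fix $\vac$. For fixed $d$, distinct $\bm$ give distinct basis
vectors $\bm^\sharp\vac$. Thus $\sum_{\deg'\bm=-e}c_\bm\bm^\sharp\vac$ is a
nonzero vector of level $e$.

By the analogue of (\ref{tri}) for covectors, this vector pairs nontrivially with
some $\langle0|\bu^\sharp$, where $\bu^\sharp$ is a product of positive modes and
$\deg'\bu=e$. For this $\bu$ we have $\sum_\bm c_\bm g_{\bu\bm}\ne0$.~~$\Box$

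\medskip
\noindent{\it Proof of Theorem \ref{thm:whit}.}
Write $m=\sum c_\bm\bm\vac$ and $\pp_0=\pp\cap\A$. Suppose first that $\pp_0=0$.
Let $e$ be the least value of $-\deg\bm$ with $c_\bm\ne0$. If $\deg\bu=e$, then by
(\ref{deg}) only the terms with $\deg\bm=-e$ contribute to $\psi(\bu m)$. The
assertion follows from Lemma \ref{lem:gen}.

If $\pp$ contains no factor of (\ref{kac}), some word of level $-d$ sends $m$ to a
nonzero multiple of $\vac$, and we are done.

In the remaining case, $\pp_0\ne0$ and $\pp$ contains a factor of (\ref{kac}). By
$W$-invariance we may assume that this factor is $1-q_1^rq_2^sX_o$. Since $\pp$
has height at most two, it defines a prime of height one in $k(\pp_0)[P]$. Hence
$X_o\in k(\pp_0)$, and the $X_i$ with $i\ne o$ are algebraically independent over
$k(\pp_0)$. The rank of $(g_{\bu\bm})$ at $\pp$ is therefore at least its rank at
$X_i=0$ $(i\ne o)$. Lemma \ref{lem:inf} completes the proof.~~$\Box$

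\section{Character formula}\label{s4}

From now on $q_1,q_2,\tau$ are nonzero complex numbers with $\tau^2=q_1q_2$, and
\emph{none of $q_1,q_2,q_1q_2$ is a root of unity}. We fix
$a\in\Hom(P,\C^\times)$ and compute $\ch L(a)=\sum_d\dim L(a)_d\,\zeta^d$.

\subsection{Character formula}

Set
$$
\Xi=\{(\beta,r,s)\in Q\times\Z^2\mid e^\beta(a)=q_1^rq_2^s\},\qquad
\Phi=\{(\alpha,r,s)\in\Xi\mid\alpha\in\Delta\}.
$$
We give $\Xi$ the bilinear form pulled back from $Q$, and regard $r,s$ as linear
functions on it. The image $\Delta_a$ of $\Phi$ in $\Delta$ is a root subsystem.
The kernel of $\Xi\to Q$ is either zero or generated by a vector $(0,r_0,s_0)$
with $r_0>0$ and $s_0\ne0$. We call these the \emph{finite} and the \emph{affine}
case.

In the finite case, let $\kk$ be the semisimple Lie algebra with root system
$\Delta_a$. In the affine case, let $\kk$ be the direct sum of the untwisted affine
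Kac--Moody algebras of the components of $\Delta_a$. Lift a base of $\Delta_a$ to
$\Phi$, and send the null root of each affine component to $(0,r_0,s_0)$. This
maps the root lattice of $\kk$ to $\Xi$, preserves the forms, and identifies the
real roots of $\kk$ with $\Phi$.

We choose the positive roots so that
\begin{equation}\label{pos}
\gamma\in\Phi_+\quad\text{if}\quad r(\gamma)>0,\quad
\text{or if}\quad r(\gamma)=0\ \text{and}\ s(\gamma)<0.
\end{equation}
Such a system is cut out by a generic perturbation of $r-\epsilon s$, with
$\epsilon>0$ small. Let $\mu$ be a weight of $\kk$ with $(\mu,\gamma)=s(\gamma)$ for
all $\gamma\in\Phi$. Let $\Lambda=W_\kk\mu$ be its orbit under the Weyl group of
$\kk$. We write $M_\kk$, $L_\kk$ and $\rho$ for the Verma modules, the irreducible
modules and the Weyl vector of $\kk$.

Our {\bf main theorem} reads as follows.

\begin{thm}\label{thm:main}
Define integers $c_y$ by
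$\ch L_\kk(\mu-\rho)=\sum_{y\in\Lambda}c_y\ch M_\kk(y-\rho)$. Then
\begin{equation}\label{main}
\ch L(a)=\prod_{k\ge1}(1-\zeta^k)^{-l}\ \sum_{y\in\Lambda}c_y\,\zeta^{\,r(\mu-y)}.
\end{equation}
\end{thm}

If $\Phi$ is empty, the sum is $1$. In general the $c_y$ are given by the
Kazhdan--Lusztig theorem; see \cite[Theorem 1.1]{KT} for the affine case.

In the finite case, or if $s_0<0$, write $\mu=w\mu^-$ with $\mu^-$ antidominant and
$w$ shortest possible. The sum in (\ref{main}) is then
\begin{equation}\label{KL1}
\sum_{v\le w}(-1)^{\ell(w)-\ell(v)}P_{v,w}(1)\,\zeta^{\,r(\mu-v\mu^-)}.
\end{equation}
If $s_0>0$, write $\mu=w\mu^+$ with $\mu^+$ dominant and $w$ longest possible. The
sum is then
\begin{equation}\label{KL2}
\sum_{v\ge w}(-1)^{\ell(v)-\ell(w)}Q_{w,v}(1)\,\zeta^{\,r(\mu-v\mu^+)}.
\end{equation}
Here $P_{v,w}$ and $Q_{w,v}$ are the Kazhdan--Lusztig polynomials and the inverse
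Kazhdan--Lusztig polynomials of $W_\kk$.

\subsection{Moment graph}

Let $(R,\mm)$ be the completed local ring of $\OO$ at $(q_1,\tau,a)$. It is a power
series ring in $l+2$ variables. We write $\tilde q_1,\tilde q_2,\tilde a$ for the
tautological parameters and point with values in $R$. For
$\gamma=(\alpha,r,s)\in\Xi$, put
$$
\ell_\gamma=\log\bigl(e^\alpha(\tilde a)\,\tilde q_1^{-r}\tilde q_2^{-s}\bigr)\in\mm .
$$
In logarithmic coordinates this is a linear form, and it is additive in $\gamma$.
The $\ell_\gamma$ with $\gamma\in\Phi_+$ are pairwise non-associate primes.

For $y\in\Lambda$, let $\beta_y\in Q$ and $n_y=r(\mu-y)$ be the first two
coordinates of the image of $\mu-y$ in $\Xi$. Put
$\tilde a_y=\tilde a\,\tilde q_2^{-\beta_y}$, and let $a_y$ be its value modulo
$\mm$. If $\gamma=(\alpha,r,s)\in\Phi$ and $x=s_\gamma y$, then
\begin{equation}\label{edge}
e^\alpha(\tilde a_y)=\tilde q_1^{\,r}\tilde q_2^{\,(y,\gamma)}e^{\ell_\gamma},\qquad
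\tilde a_x=\tilde a_y\,\tilde q_2^{-(y,\gamma)\alpha},\qquad
n_x=n_y+r\cdot(y,\gamma).
\end{equation}
If moreover $\gamma\in\Phi_+$ and $(y,\gamma)>0$, we draw an edge $E:x\to y$ with
label $\ell_E=\ell_\gamma$. The edges generate a partial order on $\Lambda$, in
which $x<y$. Roots and edges with $r=0$ are called \emph{horizontal}. The
horizontal reflections generate a finite parabolic subgroup $W_h\subset W_\kk$.

Fix an integer $n\ge0$, and set $\Omega=\{y\le\mu\mid n_y\le n\}$. This set is
finite, because $W_h$ is finite and each vertex has only finitely many incoming
edges with a given value of $n_x-n_y$. It contains the interval between any two
of its elements. We enumerate $\Omega$ so that every edge goes from an earlier to
a later vertex, and so that $n_y$ weakly decreases.

By a \emph{sheaf} $\FF$ on $\Omega$ we mean free $R$-modules $\FF_y$ of finite rank,
together with a map $\FF_y\to\FF_E:=\FF_x/\ell_E\FF_x$ for each edge $E:x\to y$. A
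\emph{section} over a set of vertices is a family $(f_y)$ such that $f_y$ maps to
$f_x\bmod\ell_E$ along every edge in that set. Let
$$
d_y:\FF_y\longrightarrow\bigoplus_{E:x\to y}\FF_E
$$
be the natural map. Let $\FF^{\delta y}$ be the image, in the same direct sum, of
the sections over the vertices earlier than $y$.

The same definitions apply over the local ring $S$ at the origin of the symmetric
algebra of the Cartan subalgebra of $\kk$, with the coroots as labels. The
\emph{Braden--MacPherson sheaf} $\BB(x)$ over $S$ has zero stalks before $x$ and
stalk $S$ at $x$. For each later $y$, the map $d_y$ is a projective cover of
$\BB(x)^{\delta y}$.

Our graph is the moment graph of the block of $\kk$ containing $\mu-\rho$. This
block is non-critical, since $s_0\ne0$ in the affine case. Fiebig
\cite[Section 7]{Fie} identifies the sheaves $\BB(x)$ with the deformed truncated
projective covers in such a block. The existence of Verma flags and BGG
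reciprocity then give the two facts that we need.

\begin{itemize}
\item[(F1)] The kernel of $d_y$ on $\BB(x)_y$ is free.
\item[(F2)] $\rk\BB(x)_y=[M_\kk(y-\rho):L_\kk(x-\rho)]$.
\end{itemize}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{lem}\label{lem:det}
Let $\FF$ be a sheaf and $y$ a vertex. Suppose that, for every edge $E:x\to y$,
the map $\FF_y\to\FF_E$ is surjective after localization at $(\ell_E)$. Let
$C\subset\ker d_y$ be a free submodule of full rank, whose determinant in $\FF_y$ is
a unit times $\prod_{E:x\to y}\ell_E^{\rk\FF_x}$. Then $C=\ker d_y$.
\end{lem}

\noindent{\it Proof of Lemma \ref{lem:det}.}
At each prime of height one, $C$ and $\ker d_y$ have the same colength in $\FF_y$,
so they agree there. A free module is the intersection of its localizations at
these primes.~~$\Box$

\medskip
Choose a local homomorphism $S\to R$ sending each coroot $\gamma^\vee$ to
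$\ell_\gamma$. From now on, $\BB(x)$ denotes the sheaf obtained by this base change.

\begin{lem}\label{lem:base}
For $y\ne x$, the map $d_y$ on $\BB(x)_y$ has image $\BB(x)^{\delta y}$. Its kernel
is free and is contained in $\mm\BB(x)_y$.
\end{lem}

\noindent{\it Proof of Lemma \ref{lem:base}.}
Over $S$ this holds by construction and (F1). Consequently, over $S$, every section
on an initial segment of $\Omega$ extends to $\Omega$, and every element of a stalk
belongs to a section on $\Omega$. So all the maps $\BB(x)_y\to\BB(x)_E$ are
surjective, and the kernel $C_y$ of $d_y$ has the determinant required in
Lemma \ref{lem:det}. By that lemma, the kernel over $R$ is $C_y\otimes_SR$.

It follows, by induction along $\Omega$, that every section over $R$ on an initial
segment is an $R$-linear combination of sections over $S$. This gives the assertion
about the image.~~$\Box$

\begin{lem}\label{lem:emb}
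For each edge $E:x\to y$ there is an injective homomorphism
$$
\iota_E:M(\tilde a_x)/\ell_E\longrightarrow M(\tilde a_y)/\ell_E
$$
which raises the level by $n_x-n_y$ and satisfies $\psi\circ\iota_E=\psi$.
\end{lem}

\noindent{\it Proof of Lemma \ref{lem:emb}.}
Let $E$ belong to $\gamma=(\alpha,r,s)$, and put $B=R/\ell_E$. If $r=0$, then
$\tilde a_x=s_\alpha\tilde a_y$ over $B$ by (\ref{edge}), and we take the identity
map.

Let $r>0$, and put $s'=(y,\gamma)>0$. The fraction field $K$ of $B$ contains $\A$.
Choose $w\in W$ such that $w\alpha$ is a simple root $\alpha_j$. Over $K$ we have
$$
e^{\alpha_j}(w\tilde a_y)=\tilde q_1^{\,r}\tilde q_2^{\,s'},\qquad
e^{\alpha_j}(w\tilde a_x)=\tilde q_1^{\,r}\tilde q_2^{-s'},
$$
and no root other than $\pm\alpha_j$ takes a value in
$\tilde q_1^{\Z}\tilde q_2^{\Z}$ at these points. By (\ref{detP}),
$M(\tilde a_y)\cong F(w\tilde a_y)$ and $M(\tilde a_x)\cong F(w\tilde a_x)$ over $K$.
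By (V2) and Proposition \ref{prop:red}, there is a nonzero homomorphism
$\iota:M(\tilde a_x)\to M(\tilde a_y)$ raising the level by $rs'$. It exists after
adjoining a square root to $K$, and hence over $K$, since it solves linear equations.
It is injective, because $M(\tilde a_x)$ is irreducible over $K$ by (\ref{kac}).

The ring $B$ is factorial. Scale $\iota$ so that the coordinates of $m=\iota\vac$
lie in $B$ and have no common factor. Then $\iota$ is defined over $B$, and
$\psi\circ\iota=\psi(m)\psi$ by (\ref{whit}). In particular, $\psi(m)$ divides every
$\psi(\bu m)$.

Suppose that a prime element of $B$ divides $\psi(m)$. It defines a prime of height
two in $R$, modulo which $m\ne0$ and every $\psi(\bu m)$ vanishes. The map
$\tilde a_y:\OO\to R$ is flat, so the inverse image of this prime has height at most
two. This contradicts Theorem \ref{thm:whit}, which is a rank condition and is
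unaffected by field extension. So $\psi(m)$ is a unit, and we set
$\iota_E=\psi(m)^{-1}\iota$.~~$\Box$

\medskip
We now define a sheaf $\FF$ on $\Omega$ by
$$
\FF_y=\Hom_R\bigl(M(\tilde a_y)_{n-n_y},R\bigr),
$$
where $\FF_y\to\FF_E$ is the transpose of $\iota_E$. By Lemma \ref{lem:emb}, each
word $\bu$ gives a section $\psi\circ\bu$ over $\Omega$. Let $\Gamma$ be the $R$-span
of these sections. Let $M'_y\subset\FF_y$ be the image of $M'_{n-n_y}\otimes R$ under
the pairing at $\tilde a_y$. Let $h_y$ be the product of the labels of the horizontal
edges ending at $y$.

\begin{lem}\label{lem:ker}
The kernel of $d_y$ on $\FF_y$ is the free module $h_yM'_y$.
\end{lem}

\noindent{\it Proof of Lemma \ref{lem:ker}.}
If $E$ is not horizontal, the image of $\iota_E$ is a submodule with no component of
level zero. So $M_y'$ annihilates it, and $h_yM'_y\subset\ker d_y$.

By (\ref{edge}), the non-unit factors of (\ref{kac}) at $\tilde a_y$ and level
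$n-n_y$ correspond exactly to the non-horizontal edges $E:x\to y$ in $\Omega$. The
factor belonging to $E$ is a unit times $\ell_E$, and its exponent is
$p_l(n-n_x)=\rk\FF_x$. For a horizontal edge we have $\rk\FF_x=\rk\FF_y$. Since each
$\iota_E$ is injective, Lemma \ref{lem:det} applies.~~$\Box$

\begin{lem}\label{lem:sep}
For each $y\in\Omega$ there is $\varphi\in R\otimes_\A\OO^W$ such that
$\varphi(\tilde a_y)=h_y$, and $\varphi(\tilde a_x)=0$ for all $x$ earlier than $y$.
\end{lem}

\noindent{\it Proof of Lemma \ref{lem:sep}.}
We use Steinberg's theorem \cite{St}: the stabilizer in $W$ of a point
$b\in\Hom(P,\C^\times)$ is generated by the $s_\alpha$ with $e^\alpha(b)=1$.

First we show that $a_x\in Wa_y$ if and only if $x\in W_hy$. The implication from
right to left follows from (\ref{edge}). For the converse, put
$a(\beta)=aq_2^{-\beta}$ for $\beta\in Q$. Regard $\gamma=(\alpha,r,s)\in\Phi$ as the
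affine function $\gamma(\beta)=s-(\alpha,\beta)$ on $Q$. Then
$e^\alpha(a(\beta))=q_1^rq_2^{\gamma(\beta)}$, and $s_\gamma$ acts by
$\beta\mapsto\beta+\gamma(\beta)\alpha$. The map $z\mapsto\beta_z$ identifies $\Lambda$
with the orbit of $0$. (In an affine component of nonzero level, a weight is
determined by its finite part and its norm.)

Suppose $a_x=wa_y$, and put $\sigma(\beta)=\beta_x+w(\beta-\beta_y)$. Then
$a(\sigma\beta)=wa(\beta)$ for all $\beta$. Hence $\sigma$ permutes $\Phi$ and
preserves $r$. As it sends $\beta_y$ to $\beta_x$, it also preserves $\Lambda$. The
elements of $W_h$ satisfy the same identity, with $w$ their linear part. After
multiplying $\sigma$ by one of them, we may assume that it preserves $\Phi_+$.

Then $\sigma$ fixes the unique dominant element $z\in\Lambda$ if $s_0>0$, and the
unique antidominant element $z$ otherwise. So $wa_z=a_z$. By Steinberg's theorem,
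$\sigma$ is a product of horizontal reflections fixing $z$. Thus $x\in W_hy$.

Now let $Z$ be the image of $R\otimes\OO^W$ in $\prod_{x\in\Omega\c​up W_hy}R$ under
evaluation at the points $\tilde a_x$. It is a finite algebra over the complete local
ring $R$. So it is a product of local rings, indexed by the $W$-orbits of the $a_x$.
By what we have just proved, one factor $Z_y$ is supported exactly on $W_hy$.

The group $W_h$ acts on $R$ as a linear reflection group. The reflection $s_\gamma$
fixes the parameters and multiplies $e^\kappa(\tilde a)$ by
$e^{-(\kappa,\alpha)\ell_\gamma}$. For $\varphi\in\OO^W$ and $v\in W_h$ we have
$\varphi(\tilde a_{vy})=v(\varphi(\tilde a_y))$.

By Steinberg's theorem, the stabilizer of $a_y$ in $W$ corresponds to the stabilizer
$W_y$ of $y$ in $W_h$. So the elements $\varphi(\tilde a_y)$ are dense in $R^{W_y}$.
Since $Z_y$ is closed, it contains $(v(g))_{v\in W_h/W_y}$ for every $g\in R^{W_y}$.

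By the Borel presentation, these families generate the equivariant cohomology of the
partial flag variety with fixed point set $W_h/W_y$. So $Z_y$ contains the Schubert
class of $y$ \cite{KK}. This class is supported on $\{x\ge y\}$ and takes the value
$\pm h_y$ at $y$.~~$\Box$

\begin{lem}\label{lem:flab}
Every section of $\FF$ over an initial segment of $\Omega$ is the restriction of an
element of $\Gamma$.
\end{lem}

\noindent{\it Proof of Lemma \ref{lem:flab}.}
Let $y$ be the last vertex of the segment. By induction we may assume that the section
vanishes before $y$. By Lemma \ref{lem:ker}, its value at $y$ is then a combination of
covectors $h_y\langle0|\bu$, where $\bu$ is a word of level $n_y-n$.

Write the element $\varphi$ of Lemma \ref{lem:sep} as a polynomial over $R$ in
$\chi_1,\dots,\chi_l$. Let $\hat\varphi$ be obtained by substituting $T_i[0]$ for
$\chi_i$, in any order. Consider $\psi\circ\hat\varphi\circ\bu\in\Gamma$. If
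$n_x>n_y$, its value at $x$ is zero, because $\bu$ sends level $n-n_x$ to a negative
level. If $n_x=n_y$, its value is $\varphi(\tilde a_x)\langle0|\bu$. So it vanishes
before $y$ and equals $h_y\langle0|\bu$ at $y$.~~$\Box$

\begin{prop}\label{prop:dec}
There is an isomorphism $\FF\cong\bigoplus_{x\in\Omega}\BB(x)^{\oplus m_x}$, where
$$
m_x=\begin{cases}\dim L(a_x)_{n-n_x}&\text{if no horizontal edge ends at }x,\\
0&\text{otherwise.}\end{cases}
$$
Moreover $\Gamma\to\FF_y$ is surjective for every $y$.
\end{prop}

\noindent{\it Proof of Proposition \ref{prop:dec}.}
Suppose that the isomorphism has been constructed on the vertices earlier than $y$.
Put $I=\FF^{\delta y}$ and $J=d_y(\FF_y)$. By the induction hypothesis and
Lemma \ref{lem:base}, $I$ has projective dimension at most one. By
Lemma \ref{lem:ker}, so does $J$.

By Lemma \ref{lem:flab}, $I$ is the image of $\Gamma$ under
$\Gamma\to\FF_y\to J$. By Theorem \ref{thm:whit} and Nakayama's lemma,
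$\Gamma\to\FF_y$ is surjective at every prime of height at most two. So $J/I$ is
supported in codimension at least three.

Suppose $J/I\ne0$, and localize at a minimal prime $\pp$ of its support. The
Auslander--Buchsbaum formula shows that $I_\pp$ and $J_\pp$ have depth at least two.
So the two outer terms of the exact sequence of local cohomology
$$
H^0_\pp(J_\pp)\longrightarrow(J/I)_\pp\longrightarrow H^1_\pp(I_\pp)
$$
vanish, which is a contradiction. Hence $I=J$. By Lemma \ref{lem:flab}, the image of
$\Gamma$ in $\FF_y$ contains $\ker d_y$. It is therefore all of $\FF_y$.

Thus $d_y$ is a surjection from a free module onto $I$. It is the direct sum of a
projective cover of $I$ and the zero map on a free module $R^{m}$, where $m$ is the
dimension of the image of $\ker d_y$ in $\FF_y/\mm\FF_y$. By Lemma \ref{lem:base},
the projective cover is the stalk at $y$ of the sum of the sheaves
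$\BB(x)^{\oplus m_x}$ already found. The isomorphism therefore extends to $y$, with
$m$ new copies of $\BB(y)$.

Finally we compute $m$ from Lemma \ref{lem:ker}. If $h_y\in\mm$, then $m=0$. If
$h_y=1$, then $m$ is the rank of the pairing $M'_{n-n_y}\times M_{n-n_y}$ at $a_y$,
which is $\dim L(a_y)_{n-n_y}$.~~$\Box$

\medskip
\noindent{\it Proof of Theorem \ref{thm:main}.}
Put $\mathcal L_x=\zeta^{n_x}\ch L(a_x)$ if no horizontal edge ends at $x$, and
$\mathcal L_x=0$ otherwise. Compare the ranks of the stalks in
Proposition \ref{prop:dec} for all $n$, and use (F2). For every $y\le\mu$ we obtain
$$
\zeta^{n_y}\prod_{k\ge1}(1-\zeta^k)^{-l}
=\sum_{x\le y}[M_\kk(y-\rho):L_\kk(x-\rho)]\,\mathcal L_x .
$$
Each power of $\zeta$ involves only finitely many vertices. The matrix of
multiplicities is unitriangular, and the row $\mu$ of its inverse is $(c_y)$. So
$\mathcal L_\mu$ equals the right side of (\ref{main}). By (\ref{pos}), no horizontal
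edge ends at $\mu$, so $\mathcal L_\mu=\ch L(a)$.~~$\Box$

\begin{cor}\label{cor:verma}
Every nonzero homogeneous homomorphism $M(a')\to M(a)$ is injective. Those raising the
level by a given amount form a space of dimension at most one.
\end{cor}

\noindent{\it Proof of Corollary \ref{cor:verma}.}
Since $\Gamma\to\FF_\mu$ is surjective for all $n$, the functional $\psi$ vanishes on
no nonzero graded submodule of $M(a)$. The same holds for $M(a')$. A homogeneous
homomorphism $\iota$ satisfies $\psi\circ\iota=\psi(\iota\vac)\psi$. If
$\psi(\iota\vac)=0$, then $\psi$ vanishes on the image, so $\iota=0$. Otherwise $\psi$
vanishes on the kernel, so $\iota$ is injective.~~$\Box$

\subsection{Minimal models and the conformal case}

Let $\theta$ be the highest root of $\g$.

\begin{cor}\label{cor:min}
Suppose that the multiplicative relations between $q_1$ and $q_2$ are generated by
$q_1^{r_0}q_2^{s_0}=1$, with $r_0,s_0>0$. Let $\lambda,\nu\in P$ be strictly dominant,
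with $(\lambda,\theta)<r_0$ and $(\nu,\theta)<s_0$. If
$e^\alpha(a)=q_1^{(\lambda,\alpha)}q_2^{(\nu,\alpha)}$ for all roots $\alpha$, then
$$
\ch L(a)=\prod_{k\ge1}(1-\zeta^k)^{-l}\sum_{w\in W}\sum_{\beta\in Q}(-1)^{\ell(w)}\,
\zeta^{\left(|s_0\lambda-r_0(w\nu+s_0\beta)|^2-|s_0\lambda-r_0\nu|^2\right)/(2r_0s_0)}.
$$
\end{cor}

\noindent{\it Proof of Corollary \ref{cor:min}.}
Here $\kk=\widehat\g$. The functions $r$ and $s$ are given by regular dominant weights
of levels $r_0$ and $s_0$, with finite parts $\lambda$ and $\nu$. By the Weyl--Kac
formula, $c_{v\mu}=(-1)^{\ell(v)}$. If $\hat\lambda$ is the weight representing $r$,
then
$$
2r_0s_0\,(\hat\lambda,\mu-v\mu)
=|s_0\hat\lambda-r_0v\mu|^2-|s_0\hat\lambda-r_0\mu|^2 .
$$
The weights on the right have level zero, so their norms are those of their finite
parts.~~$\Box$

\medskip
For coprime $r_0,s_0$, these are the characters of the conformal minimal series
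\cite{FKW,Ara}. In the deformed algebra $r_0$ and $s_0$ need not be coprime, because a
monomial in $q_1,q_2$ may be a nontrivial root of unity.

\begin{cor}\label{cor:conf}
Let $\varkappa\in\C\setminus\{0,1\}$ and $\lambda\in P\otimes\C$. Choose
$\varepsilon\in\C^\times$ such that $2\pi\sqrt{-1}/\varepsilon$ is not in the rational
span of $1$, $\varkappa$ and the $(\lambda,\alpha_i)$. Put
$$
q_1=e^{-\varepsilon\varkappa},\qquad q_2=e^\varepsilon,\qquad
e^\kappa(a)=e^{\varepsilon(\lambda,\kappa)}.
$$
Then $L(a)$ has the same graded dimension as the irreducible module of the principal
$W$-algebra of level $\varkappa-h^\vee$ whose highest weight is the central character
of $\lambda-\sum_i\omega_i$.
\end{cor}

\noindent{\it Proof of Corollary \ref{cor:conf}.}
After conjugating by $W$, we may assume that $(\lambda,\alpha)\notin\Z_{>0}$ for all
$\alpha>0$. We have $(\alpha,r,s)\in\Phi$ exactly when
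$s=(\lambda,\alpha)+r\varkappa$. So $\Phi$ is the set of integral real roots for the
weight of $\widehat\g$ with finite part $\lambda$ and level $\varkappa$. The function
$s$ is the pairing with this weight, $r$ is the energy grading, and the usual positive
roots satisfy (\ref{pos}).

By \cite[Section 7.7]{Ara}, the conformal graded dimension is obtained as follows.
Expand the corresponding irreducible character of $\widehat\g$ in Verma characters,
and replace a Verma character of energy $m$ by $\zeta^m\prod_k(1-\zeta^k)^{-l}$. By
\cite[Theorem 1.1]{KT}, the result is given by (\ref{KL1}) or (\ref{KL2}).~~$\Box$

\section{Conclusion and Discussion}\label{s5}

We have expressed every irreducible highest weight character of ${\cal W}_{q,t}(\g)$
of type $ADE$ through Kazhdan--Lusztig polynomials, when none of $q_1,q_2,q_1q_2$ is
a root of unity (see (\ref{main})). The character depends only on the rank of $\g$,
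the root system $\Phi$ and the two functions $r,s$ on it. This explains why the
deformation leaves the characters of the minimal models unchanged.

Three cases are not treated here. At roots of unity, the Heisenberg algebra or the
currents (\ref{T}) can degenerate, and already the deformed Virasoro algebra behaves
differently \cite{BP}. For non-simply laced $\g$, the method requires analogues of
Proposition \ref{prop:red} and Theorem \ref{thm:whit}. For the superalgebras
${\cal W}_{q,t}\bigl(A(M,N)\bigr)$ of \cite{Kojima}, the fermionic screening currents
give a second kind of rank one problem. It would be interesting to find the graph and
the sheaves that describe their characters.

\appendix
\section{Reduction to rank one}\label{app}

We prove Proposition \ref{prop:red}. Put
$$
\mathsf S(z)=f(z)f(\tau^2z)=\frac{(1-q_1z)(1-q_2z)}{(1-z)(1-\tau^2z)},
$$
so that $\mathsf S(\tau^{-2}z)=\mathsf S(z^{-1})$. Normal ordering gives
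\begin{align}
\Theta(z_1,\dots,z_m)&:=\prod_{b,c=1}^m\Bigl(1-\tau^2\frac{z_b}{z_c}\Bigr)
\prod_{b<c}f\Bigl(\frac{z_c}{z_b}\Bigr)\mathsf T(z_1;u)\cdots\mathsf T(z_m;u)\notag\\
&=\prod_{b,c=1}^m\Bigl(1-\tau^2\frac{z_b}{z_c}\Bigr)
\sum_{J\subset\{1,\dots,m\}}\ \prod_{b\notin J,\,c\in J}\mathsf S\Bigl(\frac{z_b}{z_c}\Bigr)
:\prod_{b=1}^m\mathsf Y(z_b)\prod_{c\in J}A_j(z_c/\tau)^{-1}:.\label{theta}
\end{align}
The last expression is symmetric, so its simple poles at $z_b=z_c$ cancel. Thus the
matrix elements of $\Theta$ are symmetric Laurent polynomials. By the first line,
$\phi$ intertwines the operators $\Theta$ for $uc$ and for $u$. We shall express
$T_i(z)$ in terms of $\Theta$.

Fix $v_k$ for all $k\ne j$. Let $U$ be the direct sum of the $V_k$ with $k\sim j$,
together with the framing space if $j=i$. Put $m=\dim U$. The arrows at $j$ form two
maps $\sigma:V_j\to U$ and $\pi:U\to V_j$. With suitable signs, the moment map
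equation at $j$ is $\pi\sigma=0$.

We use the stability condition that no nonzero invariant graded subspace is
annihilated by the map to the framing. It implies that $\sigma$ is injective. Given
this, stability depends only on $\eta=\sigma\pi\in\End U$ and on the arrows not meeting
$j$. Indeed, a destabilizing subspace $S'\subset\bigoplus_{k\ne j}V_k$ for these data
extends to one for the whole quiver by adding $\pi(S'\cap U)$. Conversely, a
destabilizing subspace for the whole quiver has a nonzero part away from $j$. The
moment map equations at the nodes $k\ne j$ also depend only on these data.

Let $\mathcal Z$ be the moduli space of stable data consisting of $\eta$ and the arrows
not meeting $j$, with no equations imposed. It is smooth and independent of $v_j$. It
is projective over an affine cone, so its $\C^\times$-fixed locus is projective. In the
Grassmann bundle of subspaces $\tau V_j\subset U$ over $\mathcal Z$, the variety
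$\mathfrak M_v$ is the zero scheme of a section of
$$
\mathcal N=\tau^{-2}\,\frac{\End U}{\Hom(U/\tau V_j,\tau V_j)}\ \oplus\
\tau^{-2}\bigoplus_{k\ne j}\End V_k .
$$
If $\mathfrak M_v$ is nonempty, its codimension equals the rank of $\mathcal N$. So in
all cases its structure sheaf has the class $\Lambda_{-1}\mathcal N^*$. Its tangent
class is
$$
\Hom(\tau V_j,U/\tau V_j)+\tau^{-2}\Hom(U/\tau V_j,\tau V_j)+\mathcal T',
$$
where $\mathcal T'$ is a virtual bundle on $\mathcal Z$ independent of $v_j$. The class
$\Lambda_{-1/q_1}(\mathcal T'^*)$ is defined in the localized $K$-theory of
$\mathcal Z$ with coefficients in $K$, because $q_1$ and $\tau$ are algebraically
independent.

Let $z_1,\dots,z_m$ be the Chern roots of $U$. We push the summand of (\ref{T}) forward
to $\mathcal Z$ by the formula for a Grassmann bundle. This gives a sum over the subsets
$J$ of size $v_j$, in which $V_j$ has the Chern roots $z_c/\tau$ $(c\in J)$. The bundle
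$\tau^{-2}\End U$ contributes $\prod_{b,c}(1-\tau^2z_b/z_c)$. Each pair $b\notin J$,
$c\in J$ contributes in addition
$$
q_1\,\frac{(1-q_1^{-1}z_c/z_b)(1-q_1^{-1}\tau^2z_b/z_c)}{(1-z_c/z_b)(1-\tau^2z_b/z_c)}
=\mathsf S(z_b/z_c).
$$
The remaining scalar factors do not depend on $v_j$.

Furthermore, $:Y_i(z)\prod_{k\ne j}A_k(zV_k)^{-1}:$ is the product of
$:\prod_b\mathsf Y(zz_b):$ and a vertex operator $\Theta^\perp(z)$ on $F^\perp$. The zero
mode of $\Theta^\perp$ is a monomial in $e^{\omega_j}/u$ and the $e^{\omega_k}$ with
$k\ne j$. It therefore takes the same value for $(a,u)$ and for $(ac^{\alpha_j},uc)$.

Summing over $0\le v_j\le m$ and comparing with (\ref{theta}), we find
$$
T_i(z)=\sum_{(v_k)_{k\ne j}}\chi\bigl(\mathcal Z,\ \mathcal E\otimes
\Theta(zz_1,\dots,zz_m)\otimes\Theta^\perp(z)\bigr),
$$
where $\mathcal E$ is a scalar class independent of $a$. The map $\phi\otimes1$
intertwines each term.~~$\Box$

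\end{document}
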